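\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\renewcommand\labelenumi{(\arabic{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\allowdisplaybreaks

\begin{document}
\title{Classification of integrable classical systems\\ of Calogero--Moser--Sutherland type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

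\begin{abstract}
We study classical Hamiltonians $H=\frac12p^2+V(x)$ in any dimension. The potential is an arbitrary rational function with non-isotropic poles on an abelian variety, or such a function on an algebraic torus with no growth at infinity. We prove that $H$ is Liouville integrable with meromorphic integrals if and only if it is an orthogonal sum of one-dimensional systems and Calogero--Moser--Sutherland systems of root systems. In particular, the classical $AG_2$ system is not integrable unless it reduces to $A_2$, which answers a question of Feigin and Vrabec. We also classify the integrable rational Calogero--Moser Hamiltonians associated with real configurations of vectors.
\end{abstract}

\section{Introduction}

The many-body systems of Calogero, Sutherland and Moser (CMS) \cite{C,S,M} were extended to root systems by Olshanetsky and Perelomov \cite{OP}. Further elliptic versions were found by Inozemtsev \cite{I}, by Ochiai, Oshima and Sekiguchi \cite{OOS}, and by D'Hoker and Phong \cite{DP}. All these systems are integrable, both classical and quantum \cite{Op,H1,H2,EFMV}. A basic problem is to determine which other potentials of this kind are integrable.

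In the quantum case there are other examples. They include the deformed root systems of Chalykh, Feigin and Veselov \cite{CFV} and of Sergeev and Veselov \cite{SV}; see \cite{BC} for further families. Another example is the configuration $AG_2$ of Fairley and Feigin. Feigin and Vrabec proved that the corresponding operator is integrable \cite{FV}, and bispectral for integer values of the parameter \cite{FV2}. They asked in \cite{FV} whether the classical system with the same potential is integrable, and they suggested that it may not be.

The converse results known to us for such singular potentials prescribe the highest terms of the integrals. For quantum integrals with constant symbols, Berest and Veselov showed that the poles lie on hyperplanes \cite{BV}, and Taniguchi obtained reflection symmetry for non-integer multiplicities \cite{T}. Integrals whose symbols are the basic invariants of a classical Weyl group are studied in \cite{OOS,O}, and Braden characterised the classical system of type $A$ by permutation symmetry and a cubic integral \cite{Br}. For potentials without poles, namely finite sums of exponentials, there are results of Kozlov and Treshchev on polynomial integrals \cite{KT} and of Combot on rational integrals \cite{Co}.

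In this paper we solve the classical problem with no ansatz for the potential or for the integrals. Let $\ip{\cdot}{\cdot}$ be the standard bilinear form on $\C^n$, let $V$ be a meromorphic function on $\C^n$, and let $\Omega$ be the complement of its polar set. We call the Hamiltonian
\begin{equation}\label{H}
H=\tfrac12\ip pp+V(x)
\end{equation}
\emph{integrable} if there are $n$ functionally independent meromorphic functions on $\Omega\times\C^n$ which Poisson commute with $H$ and with each other. These functions may be transcendental in $p$, they may have essential singularities at the poles of $V$, and they need not be periodic.

Let $G=\C^n/\Gamma$ be an abelian variety (the \emph{elliptic case}), or let $\Gamma$ be generated by a basis of $\C^n$, so that $G\cong(\C^\times)^n$ (the \emph{trigonometric case}). We call a rational function $V$ on $G$ \emph{admissible} if
\begin{itemize}
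\item[(a)] the normal to each component of its polar divisor is non-isotropic at a generic point;
\item[(b)] in the trigonometric case, the Newton polytope of the numerator of $V$ is contained in that of the denominator.
\end{itemize}
Condition (a) excludes degenerate potentials such as $\wp(x_1+ix_2)$, and condition (b) excludes exponential terms of Toda type. For example, the generalised CMS potentials $\sum g_\alpha\sinh^{-2}(\ip\alpha x+c_\alpha)$ and $\sum g_\alpha\wp(\ip\alpha x+c_\alpha)$ are admissible for any finite set of non-isotropic vectors $\alpha$ in the $\Z$-span of a basis of $\C^n$.

We now list the known integrable potentials. For a lattice $\Lambda\subset\C$ of rank two let $\wp_\Lambda$ be the Weierstrass function, and for $\Lambda=i\pi\omega\Z$ let $\wp_\Lambda(z)=\omega^{-2}\sinh^{-2}(z/\omega)$. A \emph{root system potential} is a function
\begin{equation}\label{RS}
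\sum_{\alpha\in R_+\ \text{long}}u(\ip\alpha x)+\sum_{\alpha\in R_+\ \text{short}}\widetilde u(\ip\alpha x)
\end{equation}
on the complex span of an irreducible root system $R$ of rank $r\ge2$, in one of the following cases. Here $\Lambda,\widetilde\Lambda$ are non-zero discrete subgroups of $\C$, and the coefficients are arbitrary complex numbers.
\begin{enumerate}
\item $R=A_r,D_r,E_r$, all roots count as long, and $u=g\wp_\Lambda$.
\item $R=F_4,G_2$ and $u=g\wp_\Lambda$, $\widetilde u=\widetilde g\wp_{\widetilde\Lambda}$, where $\nu\widetilde\Lambda\subset\Lambda\subset\widetilde\Lambda$ with $\nu=2,3$, respectively.
\item $R=B_r$, $r\ge3$, and $u=g\wp_\Lambda$, $\widetilde u(z)=\sum_{\omega\in\widetilde\Lambda/\Lambda}\widetilde g_\omega\wp_\Lambda(z-\omega)$, where $\widetilde\Lambda=\frac12\Lambda$.
\item $R=B_2$ and $u(z)=\sum_{\omega\in\Lambda/2\widetilde\Lambda}g_\omega\wp_{2\widetilde\Lambda}(z-\omega)$, $\widetilde u(z)=\sum_{\omega\in\widetilde\Lambda/\Lambda}\widetilde g_\omega\wp_\Lambda(z-\omega)$, where $2\widetilde\Lambda\subset\Lambda\subset\widetilde\Lambda$.
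\end{enumerate}
The function \eqref{RS} is invariant under the Weyl group and under translations by $\Lambda\alpha^\vee$ for long $\alpha$ and $\widetilde\Lambda\alpha^\vee$ for short $\alpha$. Hence it is invariant under the orthogonal reflection in each of its polar hyperplanes. Our main result says that this list is complete.

\begin{theorem}\label{main}
Let $V$ be admissible. Then the Hamiltonian \eqref{H} is integrable if and only if, after a shift of the origin, there is an orthogonal decomposition $\C^n=U_1\oplus\dots\oplus U_s$ such that
$$V=\mathrm{const}+V_1+\dots+V_s,$$
where $V_i$ is a function on $U_i$, and for each $i$ either $\dim U_i=1$ or $V_i$ is a root system potential.
\end{theorem}

The rational case has a different answer, since any potential of degree $-2$ on the plane is integrable. By the \emph{components} of a finite set of vectors we mean the connected components of the graph in which non-orthogonal vectors are joined.

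\begin{theorem}\label{rational}
Let $\A\subset\R^n$ be a finite set of pairwise non-collinear unit vectors, and let $V=\sum_{\alpha\in\A}g_\alpha\ip\alpha x^{-2}$ with $g_\alpha\in\C\setminus\{0\}$. Then the Hamiltonian \eqref{H} is integrable if and only if every component of $\A$ of rank at least three consists of the normals to all the mirrors of a finite Coxeter group, with coefficients $g_\alpha$ invariant under this group.
\end{theorem}

Let us give two applications. Let $\alpha_i$ and $\beta_i$ be the long and short positive roots of $G_2$, with $\beta_2=\beta_1+\beta_3$. The $AG_2$ potential of \cite{FV} is
\begin{equation}\label{AG2}
V=\sum_{i=1}^3\left(\frac{m(m+1)\ip{\alpha_i}{\alpha_i}}{\sinh^2\ip{\alpha_i}x}+\frac{(3m+1)(3m+2)\ip{\beta_i}{\beta_i}}{\sinh^2\ip{\beta_i}x}-\frac{2\ip{\beta_i}{\beta_i}}{\cosh^2\ip{\beta_i}x}\right).
\end{equation}

\begin{corollary}
The classical Hamiltonian with the potential \eqref{AG2}, $m\in\C$, is integrable if and only if $m=0$ or $m=-1$.
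\end{corollary}

\begin{proof}
The potential has non-parallel, non-orthogonal polar lines. So if it is integrable then it is a root system potential, up to a shift and a constant. The reflection in the polar line $\ip{\beta_1}x=i\pi/2$ sends $\ip{\beta_2}x$ to $\ip{\beta_3}x+i\pi/2$. Invariance under it forces $(3m+1)(3m+2)=2$, that is $m(m+1)=0$. In this case $V$ is the $A_2$ potential with the roots $2\beta_i$.
\end{proof}

\begin{corollary}
Let $u=\sinh^{-2}$ or $u=\wp$ with $N\ge3$, or let $u(z)=z^{-2}$ with $N\ge4$. Let $m_i>0$, and suppose that the pairs with $g_{ij}\ne0$ form a connected graph on $\{1,\dots,N\}$. Then
$$\sum_{i=1}^N\frac{p_i^2}{2m_i}+\sum_{i<j}g_{ij}u(x_i-x_j)$$
is integrable if and only if all the masses $m_i$ are equal and all the couplings $g_{ij}$ are equal.
\end{corollary}

\begin{proof}
In orthonormal coordinates the normals to the poles are $\alpha_{ij}=e_i/\sqrt{m_i}-e_j/\sqrt{m_j}$ with $g_{ij}\neq0$. If the system is integrable then they are the normals to all the mirrors of an irreducible finite Coxeter group of rank $N-1$. Such a group has at least $N(N-1)/2$ mirrors, with equality only in type $A$. Hence all $g_{ij}\ne0$, and the angle between $\alpha_{ij}$ and $\alpha_{jk}$ gives $(1+m_j/m_i)(1+m_j/m_k)=4$. Taking $m_j$ minimal we see that the masses are equal. The couplings are then equal by invariance. The converse is the usual CMS case.
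\end{proof}

The proofs use the monodromy of fast trajectories in complex time. Branching of solutions as an obstruction to integrability goes back to Kozlov (see \cite{K}), and it was developed by Ziglin \cite{Z} and by Morales-Ruiz and Ramis \cite{MR}. The perturbative criteria of \cite{K,Y} require the integrals to be holomorphic or meromorphic in the small parameter. Our small parameter is the inverse energy, and the integrals may have an essential singularity where it vanishes. To deal with this we use iterated commutators of maps close to the identity, an idea of Ghys \cite{G}. We show that integrability forces a certain Lie algebra of Melnikov functions to be solvable (Theorem~\ref{solv}). This criterion applies to any meromorphic potential.

The paper is arranged in the following way. Section~\ref{prelim} contains three algebraic lemmas. In Section~\ref{monodromy} we prove the solvability criterion and compute the monodromy around a polar hyperplane. Theorem~\ref{main} is proved in Section~\ref{proof}, and Theorem~\ref{rational} in Section~\ref{ratsec}. Some open questions are listed in Section~\ref{concl}.

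\section{Preliminary algebraic lemmas}\label{prelim}

For a subspace $L$ of a complex Lie algebra put $L^{(0)}=L$ and $L^{(j+1)}=[L^{(j)},L^{(j)}]$. The algebra is called \emph{weakly solvable} if for every finite-dimensional subspace $L$ we have $L^{(j)}=0$ for some $j$. This property passes to subalgebras and quotients. The first lemma is a Lie algebra counterpart of results of Ghys, Rebelo--Reis and Rib\'on on pseudo-solvable groups \cite{G,RR,R}. For solvable algebras the bound on the derived length is due to Epstein and Thurston \cite{ET}.

\begin{lemma}\label{weak}
Let $\g$ be a weakly solvable Lie algebra of germs of holomorphic vector fields at a point of $\C^N$. Then $\g^{(2N)}=0$.
\end{lemma}

\begin{proof}
We may assume that $\g$ is finitely generated, so that its elements are defined on a common ball. Fix any point of this ball. It is enough to show that if the values of $\g$ at this point span a non-zero space, then the values of $\g^{(2)}$ span a smaller one. Indeed, the same statement then applies to $\g^{(2)},\g^{(4)},\dots$

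The fields vanishing at the point form a proper subalgebra of finite codimension. Let $\mathfrak n$ be a maximal proper subalgebra containing it. We will show that $\g^{(2)}\subset\mathfrak n$. The image of $\mathfrak n$ in $\mathfrak{gl}(\g/\mathfrak n)$ is finite-dimensional and weakly solvable, hence solvable. By Lie's theorem there is $X\notin\mathfrak n$ such that $\mathfrak n+\C X$ is a subalgebra. Thus $\g=\mathfrak n+\C X$.

Let $\pi$ be the functional with kernel $\mathfrak n$ and $\pi(X)=1$. Then
$$\pi([A,B])=\pi(A)\pi([X,B])-\pi(B)\pi([X,A]).$$
Therefore $A\mapsto\pi(e^{t\ad X}A)\partial_t$ is a homomorphism $\g\to\C[[t]]\partial_t$, and its kernel lies in $\mathfrak n$. If its image had dimension at least three, it would contain three fields with orders of vanishing $i<j<k$. Their brackets have the distinct orders $i+j-1$, $i+k-1$, $j+k-1$, and iterating this contradicts weak solvability. So the image has dimension at most two, and $\g^{(2)}$ lies in the kernel.
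\end{proof}

The next lemma will show that a certain residue does not vanish.

\begin{lemma}\label{positive}
Let $\mu\ge2$, $N\geq 1$ and $1\le r\le\mu$ be integers such that $\mu N>r$ and $(\mu,r)\ne(2,2)$. Let
\begin{equation}\label{f}
f(w)=\sum_{j\ge0}\binom{2j}j\frac{w^j}{4^j(1-\mu j)}.
\end{equation}
Then the coefficient of $w^N$ in $f(w)^{r-1}(1-w)^{-1/2}$ is positive.
\end{lemma}

\begin{proof}
Put $\theta=1/(2\mu-2)$, and write $f=1-\sum_{j\ge1}b_jw^j$ and $(1-w)^\theta=1-\sum_{j\ge1}c_jw^j$. All $b_j,c_j$ are positive, $b_1=c_1=\theta$, and
$$\frac{c_{j+1}}{c_j}-\frac{b_{j+1}}{b_j}=\frac{j-\theta}{j+1}-\frac{(j+\frac12)(\mu j-1)}{(j+1)(\mu j+\mu-1)}=\frac{\mu j(\frac12-\theta)}{(j+1)(\mu j+\mu-1)}.$$
Hence $b_j\le c_j$, and so the coefficient of $w^j$ in $-\log f$ is at most $\theta/j$. Both inequalities are strict if $\mu\ge3$ and $j\ge2$. Thus the coefficient of $w^j$ in $\log\big(f^{r-1}(1-w)^{-1/2}\big)$ is at least $(\frac12-(r-1)\theta)/j\ge0$. It is positive for $j=N$, because either $r<\mu$, or $r=\mu\ge3$ and $N\ge2$. The statement follows by exponentiating.
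\end{proof}

The last lemma is needed only in the rational case. Consider Laurent polynomials in $X,Y$ with the Poisson bracket
\begin{equation}\label{mono}
\{X^aY^b,X^cY^d\}=(ad-bc)X^{a+c-1}Y^{b+d-1}.
\end{equation}

\begin{lemma}\label{monomial}
For integers $K,l>0$ and $j\ge0$ the Lie algebra generated by $X^{-K}$ and $X^jY^{-l}$ is not solvable.
\end{lemma}

\begin{proof}
The algebra is not abelian, and its derived algebra is spanned by monomials with negative powers of $Y$. Suppose that it is solvable. Its last non-zero derived algebra is then an abelian ideal spanned by monomials $X^aY^b$ with $b<0$. Taking the bracket with $X^{-K}$ we see that $X^{a-K-1}Y^{b-1}$ is in the ideal too. These two monomials commute, so $a=(K+1)b$ for every monomial in the ideal. It follows that $\{X^aY^b,X^jY^{-l}\}$ is a non-zero multiple of $X^{a+j-1}Y^{b-l-1}$. This monomial lies in the ideal, so $j-1=-(K+1)(l+1)$, which is impossible.
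\end{proof}

\section{The monodromy algebra}\label{monodromy}

In this section $V$ is any meromorphic function on $\C^n$. The gradient $\nabla$ and the directional derivatives $\partial_v$ are taken in $x$, and $\{F,F'\}=\ip{\nabla F}{\nabla_pF'}-\ip{\nabla_pF}{\nabla F'}$. The Hamiltonian field of $F$ is $(\nabla_pF,-\nabla F)$. We put
$$H_\varepsilon=\tfrac12\ip pp+\varepsilon V(x).$$
If $H$ is integrable then so is $H_\varepsilon$ for every $\varepsilon\ne0$, by rescaling of $p$.

Fix $x_0\in\Omega$ and $p_0\ne0$. The set $T=\{t\in\C:x_0+tp_0\in\Omega\}$ has discrete complement. Let $\gamma$ be a loop in $T$ based at $0$. For $(x,p,\varepsilon)$ near $(x_0,p_0,0)$, the trajectory of $H_\varepsilon$ starting at $(x,p)$ can be continued along $\gamma$. We denote its final point by $\Phi_\gamma(x,p)$. This \emph{monodromy map} is holomorphic in $(x,p,\varepsilon)$, it is symplectic, and it is the identity at $\varepsilon=0$. It preserves every meromorphic first integral of $H_\varepsilon$. The germs $\Phi_\gamma$ at $(x_0,p_0,0)$ form a group under composition.

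\begin{lemma}\label{melnikov}
Let $\Phi_\gamma=\id+\varepsilon^a\xi+O(\varepsilon^{a+1})$ with $\xi\ne0$. Then $\xi$ is the Hamiltonian field of a unique germ $M_\gamma$ which is homogeneous of degree $1-2a$ in $p$, and $\ip p{\nabla M_\gamma}=0$. The linear span $\m$ of all the germs $M_\gamma$ is closed under the Poisson bracket. For any $\gamma$, the coefficient of $\varepsilon$ in $\Phi_\gamma$ is the Hamiltonian field of $\oint_\gamma V(x+tp)\,dt$.
\end{lemma}

\begin{proof}
The equations of motion are invariant under $(p,\varepsilon,t)\mapsto(sp,s^2\varepsilon,t/s)$, and for $s$ near $1$ this does not change the homotopy class of $\gamma$. So the components $\xi^x,\xi^p$ of the symplectic field $\xi$ are homogeneous in $p$ of degrees $-2a$ and $1-2a$. By Euler's formula $\xi$ has the homogeneous Hamiltonian
\begin{equation}\label{euler}
M_\gamma=\ip p{\xi^x}/(1-2a).
\end{equation}
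Conservation of $H_\varepsilon$ gives $\ip p{\nabla M_\gamma}=0$. The group commutator of $\id+\varepsilon^a\xi+\dots$ and $\id+\varepsilon^b\xi'+\dots$ equals $\id\pm\varepsilon^{a+b}[\xi,\xi']+\dots$, so $\m$ is closed under the bracket. The last statement follows by solving $\ddot x=-\varepsilon\nabla V$ to first order.
\end{proof}

We call $M_\gamma$ the \emph{Melnikov function} of $\gamma$, and we put $M_\gamma=0$ if $\Phi_\gamma=\id$. We call $\m$ the \emph{monodromy algebra} of the line $x_0+\C p_0$. By homogeneity it contains no non-zero constants, so it is isomorphic to the algebra of its Hamiltonian fields.

A germ $M$ with $\ip p{\nabla M}=0$ will be called a \emph{function on lines}. We always extend it along the whole line by $M(x+tp,p)=M(x,p)$. Moving the base point along a path in $T$ conjugates $\Phi_\gamma$ by the flow, which is the free flow at $\varepsilon=0$. So $M_\gamma$, as a function on lines, depends only on the free homotopy class of $\gamma$.

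\begin{theorem}\label{solv}
If $H$ is integrable then the monodromy algebra of every line satisfies $\m^{(4n)}=0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{weak} it suffices to show that $\m$ is weakly solvable. Let $S_0$ be a finite set of monodromy maps which is closed under inversion, and put
$$S_{j+1}=\{\Phi\Psi\Phi^{-1}\Psi^{-1}:\Phi,\Psi\in S_j\}.$$
These sets are also closed under inversion. We will prove that $S_j=\{\id\}$ for some $j$. By the above formula for commutators, this gives $L^{(j)}=0$ for the span $L$ of the Melnikov functions of $S_0$. Every finite-dimensional subspace of $\m$ lies in such a span.

We use the maximum norm on $\C^{2n}$, and we write $B(\rho)$ for the ball centred at $(x_0,p_0)$. Choose $\rho$ and then $\varepsilon_0$ so that for $|\varepsilon|<\varepsilon_0$ all maps in $S_0$ are holomorphic on $B(\rho)\subset\Omega\times\C^n$ and within $\rho/32$ of the identity. Put $\delta_j=2^{-j-5}\rho$, $\rho_0=\rho$ and $\rho_{j+1}=\rho_j-8\delta_j$. Then $\rho_j>\rho/2$.

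We claim that for $|\varepsilon|<\varepsilon_0$ all maps in $S_j$ are holomorphic on $B(\rho_j)$ and within $\delta_j$ of the identity. Assume this for $j$, and let $\Phi=\id+\phi$ and $\Psi=\id+\psi$ be in $S_j$. For $P\in B(\rho_{j+1})$ and $Q=\Phi^{-1}\Psi^{-1}(P)$ we have
$$\Phi\Psi\Phi^{-1}\Psi^{-1}(P)-P=\big(\phi(\Psi(Q))-\phi(Q)\big)-\big(\psi(\Phi(Q))-\psi(Q)\big).$$
The points $Q,\Phi(Q),\Psi(Q)$ lie in $B(\rho_j-4\delta_j)$, where the derivatives of $\phi$ and $\psi$ have norm at most $1/4$ by Cauchy's estimate. So the right-hand side has norm at most $\delta_j/2=\delta_{j+1}$, and the claim follows.

Now fix $\varepsilon$ with $0<|\varepsilon|<\varepsilon_0$. Choose a point of $B(\rho/2)$ where the integrals $F_1,\dots,F_n$ of $H_\varepsilon$ are holomorphic with independent differentials. Complete them to Darboux coordinates $(F,\theta)$ near this point. For large $j$ the maps in $S_j$ send a fixed smaller coordinate polydisc into this chart. They preserve $F$ and the symplectic form, so on this polydisc they have the form $(F,\theta)\mapsto(F,\theta+\varphi(F))$, with $\varphi$ uniformly small. Hence for large $j$ they commute near the point. By analytic continuation, all maps in $S_{j+1}$ are the identity on $B(\rho/2)$ for this value of $\varepsilon$.

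The index $j$ depends on $\varepsilon$. However, some $j$ serves for uncountably many $\varepsilon$. As the maps are holomorphic in $\varepsilon$, we get $S_{j+1}=\{\id\}$ for this $j$.
\end{proof}

Let $D$ be an irreducible component of the polar set of $V$ in $\C^n$, and let $D^\circ$ consist of the smooth points of the polar set which lie on $D$. For $q\in D^\circ$ and $p$ transversal to $D$ at $q$, consider a small loop around $t=0$ on the line $q+tp$, based at a small $t_0\ne0$. The coefficients of its monodromy map in powers of $\varepsilon$ are holomorphic on the connected set of all such triples $(q,p,t_0)$. Hence the Melnikov functions of these loops form a single holomorphic function $M_D$ of $(q,p)$. By Lemma~\ref{melnikov},
\begin{equation}\label{first}
M_D=2\pi i\Res_{t=0}V(q+tp)\,dt,\qquad\text{unless this residue vanishes identically.}
\end{equation}

For the rest of this section let $D=\Pi$ be a hyperplane $\ip\alpha x=c$ with $\ip\alpha\alpha=1$. We write $x=(y,z)$ and $p=(\eta,\zeta)$, where $y=\ip\alpha x-c$, $\eta=\ip\alpha p$, and $z,\zeta$ are the projections to $\alpha^\perp$. Near $\Pi^\circ$ we have
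\begin{equation}\label{laurent}
V=\sum_{j\ge-\mu}v_j(z)y^j,\qquad v_{-\mu}\neq0.
\end{equation}
Let us solve the equation $\ddot x=-\varepsilon\nabla V(x)$ by a series
\begin{equation}\label{series}
x(t)=(0,z_0)+tp+\sum_{j\ge1}\varepsilon^jx_j(t).
\end{equation}
This gives equations $\ddot x_j=F_j(t)$, where $F_j$ is determined by $x_1,\dots,x_{j-1}$. We integrate the Laurent series of $F_j$ twice term by term. Let $a\le\infty$ be the first index for which $F_a$ contains $t^{-1}$ or $t^{-2}$ for generic $(z_0,p)$. Thus $x_j$ is meromorphic at $t=0$ for $j<a$, while $x_a$ contains a logarithm.

\begin{lemma}\label{local}
If $a=\infty$ then $M_\Pi=0$. Otherwise $M_\Pi\ne0$, and at the point $x=(0,z_0)$ we have
\begin{equation}\label{res}
M_\Pi=\frac{2\pi i}{2a-1}\Res_{t=0}t\ip p{F_a}\,dt,\qquad\nabla M_\Pi=-2\pi i\Res_{t=0}F_a\,dt.
\end{equation}
In particular, $M_\Pi$ is a polynomial in $p$, $\eta^{-1}$ and the values at $z_0$ of the functions $v_j$ and their derivatives. If the $z$-component of $F_a$ is holomorphic at $t=0$ for all $(z_0,p)$, then $M_\Pi$ depends only on $\eta$.
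\end{lemma}

\begin{proof}
A truncation of \eqref{series} gives initial data at $t_0$ which differ from those of the free motion by $O(\varepsilon)$. The trajectory with these data agrees with \eqref{series} along the loop up to the order of truncation. So the monodromy map is $\id+\varepsilon^a\xi+\dots$, where $\xi$ is the increment of $(x_a,\dot x_a)$ along the loop:
$$\xi^x=2\pi i\Res_{t=0}(t_0-t)F_a\,dt,\qquad\xi^p=2\pi i\Res_{t=0}F_a\,dt.$$
Now \eqref{res} follows from \eqref{euler}, since $M_\Pi$ does not depend on $t_0$. The polynomiality is clear from the recursion. Under the last assumption $\xi$ has no components along $z$ or $\zeta$. So $M_\Pi$ depends only on $(y,\eta)$, and $\eta\,\partial_yM_\Pi=\ip p{\nabla M_\Pi}=0$.
\end{proof}

The next lemma describes $M_\Pi$ when the principal part of \eqref{laurent} is constant and has no residue.

\begin{lemma}\label{higher}
Suppose that the coefficients $v_j$ with $j<0$ are constant, $v_{-1}=0$ and $\mu\ge2$.
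\begin{enumerate}
\item Let $\mu=2$, and let $k$ be the least odd number with $v_k\ne0$. Then $M_\Pi\ne0$, and on $\Pi$ we have $\nabla_zM_\Pi=C\eta^{-k-2}\nabla v_k$ with a constant $C\ne0$. If $v_k$ is constant then $M_\Pi$ depends only on $\eta$.
\item Let $\mu\ge3$, let $k\ge1$ be the least positive index for which $v_k$ is non-constant, and suppose that $v_k$ is not a polynomial. Then $M_\Pi\ne0$, and either $\nabla_zM_\Pi\ne0$ or $M_\Pi$ depends only on $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $k=\mu N-r$ with $1\le r\le\mu$; in case (1) we have $r=1$. We denote the coefficient of $\varepsilon^j$ by $[\,\cdot\,]_j$. Put $g=v_{-\mu}$, $e=\varepsilon t^{-\mu}$ and $y(t)=tY$. The equations of motion become
\begin{equation}\label{eqs}
t\ddot y=-e\sum_{l\ge-\mu}l\,v_l(z)\,t^{\mu+l}Y^{l-1},\qquad\ddot z=-e\,t^\mu\sum_{l\ge0}y^l\,\nabla v_l(z).
\end{equation}
Induction on the order in $e$ shows that, modulo $\varepsilon^a$, both $Y$ and $t^{-\mu-2}(z-z_0-t\zeta)$ are power series in $e$ and $t$, with $Y=\eta$ at $e=0$. Moreover, $Y$ modulo $t^\mu$ does not depend on $z_0$ or $\zeta$, since modulo $t^\mu$ the first equation involves only the constants $v_l$ with $l<0$. In particular,
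\begin{equation}\label{order}
[y^l]_j=O(t^{l-\mu j})\qquad\text{for }j<a.
\end{equation}
If $l\ge k$ and $j<\min(a,N)$, then this coefficient is holomorphic at $t=0$.

Suppose that $a>N$. We claim that
\begin{equation}\label{lead}
[y^k]_N=b\,t^{-r}+O(t^{1-r}),\qquad b=C_0\,\eta^{-r-2N},
\end{equation}
with a constant $C_0\ne0$. To find $b$ we may replace $Y(e,t)$ by $Y(e,0)$. Then $y$ describes the motion in the potential $\varepsilon gy^{-\mu}$. Its energy is a series in $e$ which does not depend on $t$, so it equals $\eta^2/2$. Hence $\eta\,dt=(1-w)^{-1/2}dy$, where $w=2g\varepsilon\eta^{-2}y^{-\mu}$. As $t/y$ is a series in $w$, we get $\eta t=yf(w)$ with $f$ given by \eqref{f}. Therefore
$$b=\big[\Res y^kt^{r-1}dt\big]_N=\eta^{-r}\big[\Res y^{\mu N-1}f(w)^{r-1}(1-w)^{-1/2}dy\big]_N,$$
and \eqref{lead} follows from Lemma~\ref{positive}.

(1) Put $Q=y^2$ and $h=\frac12\dot y^2+\varepsilon gy^{-2}$. Then
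$$\dot h=-\varepsilon\sum_{l\ge0}v_l(z)\frac{d(y^l)}{dt},\qquad\ddot Q=4h-2\varepsilon\sum_{l\ge0}l\,v_l(z)y^l,\qquad\ddot z=-\varepsilon\sum_{l\ge0}y^l\nabla v_l(z).$$
Each power $y^l$ which occurs here is a power of $Q$ or has $l\ge k$. By \eqref{order} and induction, $[h]_j$, $[Q]_j$ and $[z]_j$ are holomorphic at $t=0$ for $j\le\min(a,N)$. Then $y=\sqrt Q$ is single-valued to the same order, so $a>N$.

At order $N+1$ the only source of singularities is $[y^k]_N$. Modulo holomorphic functions we have $[\ddot z]_{N+1}=-b\,t^{-1}\nabla v_k(z_0)$. If $v_k$ is non-constant then $a=N+1$, and \eqref{res} gives the statement. If $v_k$ is constant then $[\ddot z]_{N+1}$ is holomorphic, while
$$[h]_{N+1}=-b\,v_kt^{-1},\qquad[\ddot Q]_{N+1}=-(2k+4)\,b\,v_kt^{-1}$$
modulo holomorphic functions. So again $a=N+1$, and $M_\Pi$ depends only on $\eta$ by Lemma~\ref{local}.

(2) The second equation \eqref{eqs} contains only the terms with $l=0$ and $l\ge k$. By \eqref{order} and induction, $[\ddot z]_j$ is holomorphic for $j\le\min(a,N)$. If $a\le N$ then we are done by Lemma~\ref{local}. If $a>N$ then
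$$[\ddot z]_{N+1}=-\sum_{l\ge k}[y^l]_N\,\nabla v_l(z_0+t\zeta)$$
modulo holomorphic functions. The polar parts of $[y^l]_N$ involve only $Y$ modulo $t^r$, so they do not depend on $\zeta$. Hence the residue of $[\ddot z]_{N+1}$ is a polynomial in $\zeta$, and its part of degree $r-1$ equals $-b\,\partial_\zeta^{\,r-1}\nabla v_k(z_0)/(r-1)!$. This is non-zero because $v_k$ is not a polynomial. So $a=N+1$ and $\nabla_zM_\Pi\ne0$.
\end{proof}

\section{Proof of the classification}\label{proof}

Until the proof of sufficiency at the end of this section, we assume that $V$ is admissible, $H$ is integrable and $n\ge2$. We put $d=4n$ and
$$\E(F)=\ip{\nabla F}{\nabla F}.$$
We write $\E^d$ for the $d$-th iterate of this non-linear operator, in which $p$ is a parameter.

Choose a subgroup $\Gamma_0\subset\Gamma$ generated by a basis of $\C^n$. We call a vector \emph{irrational} if its coordinates in this basis are real and linearly independent over $\mathbb Q$. Irrational vectors are dense in $\R\Gamma_0$, and a holomorphic function which vanishes on an open subset of $\R\Gamma_0$ vanishes near it. A line with an irrational direction returns arbitrarily close to its starting point in $G$. The following lemma uses this recurrence to turn solvability into a differential equation.

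\begin{lemma}\label{recurrence}
Let $p_0$ be irrational, $x_0\in\Omega$, and let $M$ be a function on lines near $(x_0,p_0)$. Suppose that
\begin{equation}\label{hyp}
M(x-\lambda,p)-M(x,p)\in\m
\end{equation}
for all $\lambda\in\Gamma_0$ of the form $\lambda=\tau p_0+b$ with $\tau\in\R$ and $b$ sufficiently small. Then for every $v\in\C^n$ we have $\E^d(\partial_vM)=0$ at $p=p_0$.
\end{lemma}

\begin{proof}
Since $M$ is a function on lines, we have
$$M(x-\lambda,p)=M_{b,\tau}(x,p):=M\big(x-b+\tau(p-p_0),p\big).$$
Define multilinear expressions $\mathcal B_j$ in $2^j$ functions as follows: $\mathcal B_0(F)=F$, and $\mathcal B_{j+1}$ is the Poisson bracket of $\mathcal B_j$ of the first half of the arguments with $\mathcal B_j$ of the second half. The value
\begin{equation}\label{Bd}
\mathcal B_d\big(M_{b_1,\tau_1}-M,\dots,M_{b_{2^d},\tau_{2^d}}-M\big)(x_0,p_0)
\end{equation}
is a polynomial in the $\tau_i$ whose coefficients are holomorphic in the small vectors $b_i$. By Theorem~\ref{solv} it vanishes when all $\tau_i$ are real and $\tau_ip_0+b_i\in\Gamma_0$.

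By Kronecker's theorem, any small $b\in\R\Gamma_0$ is a limit of vectors $b^{(j)}$ such that $\tau^{(j)}p_0+b^{(j)}\in\Gamma_0$ and $\tau^{(j)}\to+\infty$. If a polynomial in $\tau$ with coefficients holomorphic in $b$ vanishes at all these pairs, then its top coefficient vanishes for all small $b\in\R\Gamma_0$. So such a polynomial is zero. Applying this to one pair $(b_i,\tau_i)$ at a time, we see that \eqref{Bd} vanishes identically.

Now put $\tau_i=0$ and differentiate in the $b_i$. We find that $\mathcal B_d$ vanishes at $(x_0,p_0)$ on any collection of $x$-derivatives of $M$ of positive orders. By the Leibniz rule so do all $x$-derivatives of these expressions. Hence the expressions vanish at $(x,p_0)$ for all $x$ near $x_0$.

Define $F_0=\partial_vM$ and $F_{j+1}=\{\partial_{p_0}F_j,F_j\}$, where $\partial_{p_0}$ is the derivative in $x$ along the fixed vector $p_0$. Then $F_d$ is a linear combination of the above expressions, so $F_d(x,p_0)=0$. Each $F_j$ is a function on lines, so $\partial_{p_0}F_j=-\ip{p-p_0}{\nabla F_j}$. It follows that $F_{j+1}=\E(F_j)$ at $p=p_0$, which proves the lemma.
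\end{proof}

The function $M=M_D$ satisfies \eqref{hyp}. Indeed, by periodicity $M_D(x-\lambda,p)$ is the Melnikov function of a small loop around a point where the line meets $D+\lambda$. By analytic continuation in $(q,p)$ we obtain
\begin{equation}\label{eik}
\E^d(\partial_vM_D)=0\qquad\text{identically, for every polar component }D\text{ and every }v.
\end{equation}

\begin{proposition}\label{flat}
Every irreducible component of the polar set of $V$ in $\C^n$ is a non-isotropic hyperplane.
\end{proposition}

\begin{proof}
Suppose that a component $D$ is not a hyperplane. Near a generic point $q\in D$ we have $V=g\varphi^{-\mu}$, where $g,\varphi$ are holomorphic, $g(q)\ne0$, and $\nabla\varphi(q)$ is non-isotropic by condition (a). The second fundamental form of $D$ is non-zero at $q$, so there is a vector $p$ with $\partial_p\varphi(q)=0$ and $\partial_p^2\varphi(q)\ne0$. Fix this $p$. By the Weierstrass preparation theorem, $\varphi(x+tp)$ equals a unit times $(t-t_1(x))^2-X(x)$ near $(x,t)=(q,0)$. Here $t_1(q)=X(q)=0$, and $\nabla X(q)$ is a non-zero multiple of $\nabla\varphi(q)$.

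Let us say that a function has type $s$ if it equals $X^{-s}c(x,\sqrt X)$, where $c$ is holomorphic and non-zero at $(q,0)$. For $X(x)\ne0$ the line $x+tp$ meets $D$ transversally at $t=t_1+\sqrt X$. The residue of $V(x+tp)$ at this point has type $\mu-\frac12$, because
$$\Res_{t=\sqrt X}\,(t^2-X)^{-\mu}dt=\binom{-\mu}{\mu-1}(2\sqrt X)^{1-2\mu}.$$
So $M_D$ has type $\mu-\frac12$ by \eqref{first}. If $\partial_vX(q)\ne0$ then $\partial_vM_D$ has type $\mu+\frac12$. Since $\nabla X(q)$ is non-isotropic, $\E$ takes a function of type $s>0$ to a function of type $2s+2$. This contradicts \eqref{eik}.
\end{proof}

We call the polar hyperplanes \emph{walls}. Let $\Pi$ be a wall with a unit normal $\alpha$. The constant vector fields from $\alpha^\perp$ are tangent to the corresponding component of the polar divisor in $G$. So this component is a coset of a connected algebraic subgroup $G_\alpha$ with Lie algebra $\alpha^\perp$. The quotient $G/G_\alpha=\C/\ip\alpha\Gamma$ is an elliptic curve or $\C^\times$. Expanding $V$ in a rational local parameter on this quotient, we see that the coefficients $v_j$ in \eqref{laurent} are rational functions on the coset. In particular, their periods span $\alpha^\perp$, so $v_j$ is a polynomial only if it is constant.

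\begin{lemma}\label{constant}
For every wall $\Pi$ the function $M_\Pi$ does not depend on $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{local} the restriction of $M_\Pi$ to $\Pi$ is a polynomial in $\eta^{\pm1},\zeta$ whose coefficients are rational functions on the coset of $G_\alpha$. For a function on lines $F$ we have $\partial_yF=-\eta^{-1}\ip\zeta{\nabla_zF}$. So on $\Pi$ we have $\E(F)=B(\nabla_zF)$, where
$$B(\kappa)=\ip\kappa\kappa+\eta^{-2}\ip\zeta\kappa^2.$$
For any fixed non-zero $\kappa\in\alpha^\perp$ we have $B(\kappa)\ne0$ for generic $p$.

Suppose that one of the coefficients has a pole along a divisor in $\Pi$. Let $\kappa$ be the normal to this divisor at a generic point. For generic $p$ and $v\in\alpha^\perp$, the function $\partial_vM_\Pi$ has a pole there. Since $B(\kappa)\ne0$, so do all its iterates under $\E$. This contradicts \eqref{eik}.

Thus the coefficients are regular, and in the elliptic case they are constant. In the trigonometric case $M_\Pi$ is a finite sum of exponentials $e^{\ip\kappa z}$. If it is non-constant then for generic $p$ its Newton polytope has a vertex $\kappa\ne0$. For $\ip\kappa v\ne0$ the Newton polytope of $\E^j(\partial_vM_\Pi)$ then has the vertex $2^j\kappa$. This again contradicts \eqref{eik}.
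\end{proof}

The walls have finitely many directions. Let $\A$ consist of one unit normal for each direction.

\begin{proposition}\label{waves}
At every wall the coefficients $v_j$ with $j<0$ are constant. Moreover,
\begin{equation}\label{sum}
V=\mathrm{const}+\sum_{\alpha\in\A}u_\alpha(\ip\alpha x),
\end{equation}
where $u_\alpha$ is meromorphic on $\C$ and $u_\alpha'$ is a rational function on $G/G_\alpha$. In the trigonometric case $u_\alpha$ itself is a rational function on $G/G_\alpha\cong\C^\times$ which is finite at $0$ and $\infty$.
\end{proposition}

\begin{proof}
By \eqref{first} and Lemma~\ref{constant}, the residue
\begin{equation}\label{res1}
\Res_{t=0}V(\eta t,z+\zeta t)\,dt=\sum_{j=1}^\mu\frac{\partial_\zeta^{\,j-1}v_{-j}(z)}{(j-1)!\,\eta^j}
\end{equation}
does not depend on $z$. Its terms have different degrees in $\eta$. So each $v_{-j}$ is a polynomial, hence a constant.

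We can therefore choose $u_\alpha$ with the stated properties so that $u_\alpha(\ip\alpha x)$ has poles only at the walls normal to $\alpha$, with the same principal parts as $V$. In the elliptic case we use shifts of the Weierstrass zeta function and of its derivatives. The difference $V-\sum u_\alpha(\ip\alpha x)$ is entire.

In the trigonometric case this difference is a Laurent polynomial. It satisfies condition (b), which is preserved under sums, so it is constant. In the elliptic case its gradient is periodic, so it equals $\ip cx+\mathrm{const}$ for some vector $c$. The function $V$ has no poles on a generic coset of the identity component of the compact group $\bigcap_\alpha G_\alpha$, so it is constant there. Thus $c$ lies in the span of $\A$, and the linear term can be absorbed into the functions $u_\alpha$.
\end{proof}

Lemma~\ref{higher} leaves the possibility that $M_\Pi$ is a non-zero function of $\eta$. This does happen for one-dimensional summands of $V$. To show that it happens in no other case we need the next term of the monodromy.

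\begin{lemma}\label{split}
Let $\Pi$ be a wall with normal $\alpha\in\A$. If $M_\Pi$ is non-zero and depends only on $\eta$, then $\alpha$ is orthogonal to all the other vectors in $\A$.
\end{lemma}

\begin{proof}
By homogeneity $M_\Pi=S(\eta)=C\eta^{1-2a}$ with $C\ne0$. Let $\Phi$ be the monodromy map of the small loop around $\Pi$. Its formal logarithm is a power series in $\varepsilon$ of symplectic vector fields, which have the same homogeneity as in Lemma~\ref{melnikov}. So the logarithm has a Hamiltonian
$$\varepsilon^aS+\varepsilon^{a+1}I+\dots,$$
where $I$ is given by a formula of the form \eqref{euler}. In particular, $I$ is holomorphic on the connected set of all base points $(x,p)=(q+t_0p,p)$ with $q\in\Pi^\circ$, $\eta\ne0$ and $t_0\ne0$ small.

Since $\Phi$ preserves $H_\varepsilon$, we have $\ip p{\nabla I}=S'(\eta)\partial_\alpha V$. By \eqref{sum}, the same equation holds for the single-valued function
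$$J=S'(\eta)\sum_{\beta\in\A}\frac{\ip\alpha\beta}{\ip\beta p}\,u_\beta(\ip\beta x).$$
So $K=I-J$ is a function on lines, defined where all $\ip\beta p\ne0$.

Let $(x_0,p_0)$ be such a base point with $p_0$ irrational. The map $\Phi$ commutes with the local flow of $H_\varepsilon$. Hence moving the base point along a path in $T$ amounts to analytic continuation of $\Phi$ along this path. The continuation of $I$ along any such path is $J+K$.

Let $\lambda$ be as in Lemma~\ref{recurrence}, and join the small loop around $\Pi+\lambda$ to the base point by a path in $T$. By periodicity, the logarithm of the resulting monodromy map $\Phi_\lambda$ has the Hamiltonian $\varepsilon^aS+\varepsilon^{a+1}(J+K)(x-\lambda,p)+\dots$ Therefore $\Phi_\lambda\Phi^{-1}=\id+O(\varepsilon^{a+1})$, and its coefficient of $\varepsilon^{a+1}$ shows that
$$(J+K)(x-\lambda,p)-(J+K)(x,p)\in\m.$$
The difference $J(x-\lambda,p)-J(x,p)$ depends only on $p$, because the functions $u_\beta'$ are periodic. Taking the bracket with $S\in\m$ we see that $M=S'(\eta)\partial_\alpha K$ satisfies \eqref{hyp}. By Lemma~\ref{recurrence} and analytic continuation, $\E^d(\partial_\alpha^2K)=0$ identically.

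This equation persists when $K$ is multiplied by a function of $p$. Let $\beta\ne\alpha$. Multiply $K$ by $\ip\beta p$, and let $p$ tend to a generic point of the hyperplane $\ip\beta p=0$. Since $I$ is holomorphic there, only one term of $J$ survives, and we obtain
$$\E^d\big(\ip\alpha\beta^3u_\beta''(\ip\beta x)\big)=0.$$
On functions of $\ip\beta x$ the operator $\E$ acts as $F\mapsto(F')^2$, which preserves the presence of a pole. As $u_\beta$ has a pole, we conclude that $\ip\alpha\beta=0$.
\end{proof}

\begin{proposition}\label{mirror}
Suppose that $\alpha\in\A$ is not orthogonal to some other vector $\beta\in\A$. Then every wall $\Pi$ with normal $\alpha$ is a pole of order two, and $V$ is invariant under the orthogonal reflection in $\Pi$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{constant} and~\ref{split}, $M_\Pi$ does not depend on $z$, and it is not a non-zero function of $\eta$ alone. The residue \eqref{res1} equals $v_{-1}/\eta$, so $v_{-1}=0$ by \eqref{first}.

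The function $\partial_\alpha V$ has poles along the walls normal to $\beta$, so it is not a function of $y$ alone. Hence some $v_k$ with $k\ge1$ is non-constant, and the first such coefficient is not a polynomial. Part (2) of Lemma~\ref{higher} now excludes $\mu\ge3$. So $\mu=2$, and part (1) of that lemma shows that $v_k=0$ for all odd $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Necessity.} Consider a component $\A'$ of $\A$ with at least two vectors, and let $U$ be its span. By Proposition~\ref{mirror} the linear reflections $s_\alpha$, $\alpha\in\A'$, permute $\pm\A'$. So they generate a finite group $W$ of transformations of $U$. The radical of the form on $U$ is fixed by $W$ and has a $W$-invariant complement. This complement contains $(1-s_\alpha)U=\C\alpha$ for all $\alpha\in\A'$, so the radical is zero.

It follows that $\C^n$ is the orthogonal sum of the spans of the components and of a subspace along which $V$ is constant. We split the latter into orthogonal lines. By \eqref{sum} the potential splits accordingly, and it remains to identify the summand $V_U$ for $U$ as above.

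A finite subgroup of a complex orthogonal group is conjugate to a real one. So $W$ is an irreducible finite Coxeter group with the unit roots $\pm\A'$. Choose one wall for each simple root, and move the origin of $U$ to their intersection. Then $V_U$ is $W$-invariant.

For a root $\alpha$ let $P_\alpha\ni0$ be the set of all $c$ such that $\ip\alpha x=c$ is a wall, and let $\Lambda_\alpha$ be the group generated by $P_\alpha$. Let $g_\alpha(c)$ be the coefficient of $(\ip\alpha x-c)^{-2}$ at this wall, and put $g_\alpha=0$ outside $P_\alpha$. These data depend only on the $W$-orbit of $\alpha$. The product of the reflections in the walls $\ip\alpha x=c$ and $\ip\alpha x=0$ is the translation by $c\alpha^\vee$, where $\alpha^\vee=2\alpha/\ip\alpha\alpha$. Hence for any roots $\alpha,\beta$,
\begin{equation}\label{per}
g_\beta\ \text{is periodic with respect to}\ \ip\beta{\alpha^\vee}\Lambda_\alpha,\qquad\text{and so}\quad\ip\beta{\alpha^\vee}\Lambda_\alpha\subset P_\beta\subset\Lambda_\beta.
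\end{equation}

The set $P_\alpha$ is a finite union of cosets of $\ip\alpha\Gamma$, and it contains $2\Lambda_\alpha$. So $\Lambda_\alpha$ is discrete and contains $\ip\alpha\Gamma$ with finite index. By \eqref{per} the real number $\ip\beta{\alpha^\vee}\ip\alpha{\beta^\vee}$ maps $\Lambda_\alpha$ into itself, so it is an integer. Thus $W$ is a Weyl group. We rescale the roots to get a reduced crystallographic root system $R$, choosing $B_r$ rather than $C_r$. Property \eqref{per} remains valid.

Let $\Lambda$ and $\widetilde\Lambda$ be the groups $\Lambda_\alpha$ for the long and short roots. If the orbit of $\alpha$ contains two roots at the angle $\pi/3$, then by \eqref{per} we have $P_\alpha=\Lambda_\alpha$, and $g_\alpha$ is constant on this set. This applies to all roots in types $A,D,E,F,G$, and to the long roots of $B_r$ for $r\ge3$. If there are two root lengths, let $\nu$ be the ratio of their squares. Applying \eqref{per} to a non-orthogonal pair of a long and a short root we get $\nu\widetilde\Lambda\subset\Lambda\subset\widetilde\Lambda$. We also get that $g_\alpha$ is $\Lambda$-periodic for short $\alpha$ and $\nu\widetilde\Lambda$-periodic for long $\alpha$.

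So $V_U$ has the same principal parts as one of the potentials \eqref{RS}. By Liouville's theorem each $u_\alpha$ differs from the corresponding term of \eqref{RS} by an affine function. The total difference is affine and $W$-invariant, hence constant.

\emph{Sufficiency.} It is enough to consider a root system potential, and here integrability is known. If $\Lambda$ has rank one then \eqref{RS} is the trigonometric Olshanetsky--Perelomov potential of a possibly non-reduced root system. Its integrals are the classical limits of the operators constructed in \cite{Op,H1}.

If $\Lambda$ has rank two then the translations listed after \eqref{RS} generate a $W$-invariant lattice. In the quotient complex torus each wall becomes a component of the fixed locus of a reflection. For any $W$-invariant function $C$ on the set of such components, the classical version of the main theorem of \cite[Section~3.2]{EFMV} gives Poisson commuting meromorphic functions whose highest terms in $p$ are the basic invariants of $W$. The quadratic one comes from the square of the classical elliptic Dunkl operator. It equals $\ip pp$ plus a function on the torus whose only singularities are the principal parts $-C^2y^{-2}$ along these components (cf.\ \cite[Section~3.3]{EFMV}). For a suitable $C$ it is therefore equal to $2H$ up to a constant.
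\end{proof}

\section{Rational case}\label{ratsec}

In this section we prove Theorem~\ref{rational}. There is no recurrence now, so we compare the Melnikov functions of non-parallel walls.

Let $M_\alpha$ be the Melnikov function of the wall $\ip\alpha x=0$, and suppose that $V$ is not invariant under $s_\alpha$. Let $k$ be the least odd number for which
$$v_k(z)=-(k+1)\sum_{\beta\ne\alpha}g_\beta\ip\alpha\beta^k\ip\beta z^{-k-2}\ne0.$$
The equations of motion are invariant under $(x,t,\varepsilon)\mapsto(sx,st,s^2\varepsilon)$. So by \eqref{res} the function $M_\alpha$ is homogeneous of negative degree in $x$. Part (1) of Lemma~\ref{higher} then gives $M_\alpha=C\eta^{-k-2}v_k(z_0)$ with $C\ne0$, where $z_0=x-p\ip\alpha x/\ip\alpha p$.

For a plane $P\subset\R^n$ let $J_P$ be the orthogonal projection to $P$ followed by a rotation of $P$ through a right angle. Let $L_P=\ip{J_Px}p$ be the corresponding angular momentum. If $P$ is spanned by $\alpha$ and $\beta$, then $\eta\ip\beta{z_0}=\ip\alpha p\ip\beta x-\ip\alpha x\ip\beta p$ is a non-zero multiple of $L_P$. Collecting the terms by planes we get
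\begin{equation}\label{Ma}
M_\alpha=\sum_{P\ni\alpha}c_{\alpha,P}\,L_P^{-K_\alpha}\ne0,\qquad K_\alpha=k+2.
\end{equation}
We say that $P$ is \emph{visible from} $\alpha$ if $V$ is not $s_\alpha$-invariant, $\alpha\in P$ and $c_{\alpha,P}\ne0$. A plane is \emph{visible} if it is visible from some $\alpha\in\A$.

In the next two lemmas we assume that $H$ is integrable. A generic line meets all the walls, so by Theorem~\ref{solv} the rational functions \eqref{Ma} generate a solvable Lie algebra.

\begin{lemma}\label{two}
Let $P$ be visible from $\alpha$, and let $Q$ be visible from $\beta$. If $P$ and $Q$ are distinct and not orthogonal, then $P$ is visible from $\beta$.
\end{lemma}

\begin{proof}
Put $X=L_P$ and $Y=L_Q$. Consider a generic point with $x\in P^\perp$ and $p\in Q^\perp$. At this point
$$X=Y=0,\qquad dX=-\ip{J_Pp}{dx},\qquad dY=\ip{J_Qx}{dp},\qquad\{X,Y\}=-\ip{J_Pp}{J_Qx}.$$
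If $P\cap Q=0$ then $J_P(Q^\perp)=P$ and $J_Q(P^\perp)=Q$. Otherwise both these spaces equal the line $P\cap Q$. In either case $\{X,Y\}\ne0$ at our point. Complete $X,Y$ to local coordinates $(X,Y,w)$.

Order the pairs $(i,j)\in\Z^2$ first by $i+j$ and then by $i$. For a non-zero holomorphic germ $F$ let $\operatorname{ord}F$ be the least $(i,j)$ such that the coefficient of $X^iY^j$ in $F$ is a non-zero function of $w$. This valuation extends to meromorphic germs. The operators $X\partial_X$, $Y\partial_Y$ and $\partial_w$ do not decrease it. So the lowest term of a Poisson bracket is governed by \eqref{mono}, that is
\begin{equation}\label{ord}
\operatorname{ord}\{F,F'\}=\operatorname{ord}F+\operatorname{ord}F'-(1,1)
\end{equation}
whenever $\operatorname{ord}F$ and $\operatorname{ord}F'$ are linearly independent.

Let $P'\ne P,Q$ be another plane spanned by vectors from $\A$. At our point $J_{P'}x\ne0$ and $J_{P'}p\ne0$, so $dL_{P'}$ is not a multiple of $dX$ or of $dY$. Therefore either $\operatorname{ord}L_{P'}=(0,0)$, or $L_{P'}=AX+BY$ with holomorphic $A,B$ which are both non-zero at the point. It follows from \eqref{Ma} that $\operatorname{ord}M_\alpha=(-K_\alpha,0)$.

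Suppose that $P$ is not visible from $\beta$. The part of $M_\beta$ of the lowest total degree $-K_\beta$ in $X,Y$ is non-zero, since it has a pole along $Y=0$. It has no pole along $X=0$. So $\operatorname{ord}M_\beta=(j,-K_\beta-j)$ for some $j\ge0$. By \eqref{ord}, any iterated bracket which is non-zero for the monomials $X^{-K_\alpha}$ and $X^jY^{-K_\beta-j}$ is also non-zero for $M_\alpha$ and $M_\beta$. By Lemma~\ref{monomial} this contradicts solvability.
\end{proof}

\begin{lemma}\label{orth}
Any two distinct visible planes are orthogonal.
\end{lemma}

\begin{proof}
Suppose that $P$ and $Q$ are visible, distinct and not orthogonal. By Lemma~\ref{two}, any vector from which $P$ is visible lies in $P\cap Q$. So $P$ is visible from exactly one vector $\alpha$.

Let $V_P$ be the sum of the terms of $V$ with normals in $P$. It is not $s_\alpha$-invariant, since $c_{\alpha,P}\ne0$. Hence there is $\beta\in\A\cap P$ which is neither equal nor orthogonal to $\alpha$. If $V_P$ is $s_\beta$-invariant, we replace $\beta$ by the vector $\pm s_\beta\alpha\in\A\cap P$, which also differs from $\alpha$. In either case we obtain $\beta\ne\alpha$ in $\A\cap P$ such that $V_P$, and hence $V$, is not $s_\beta$-invariant.

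So some plane $P'$ is visible from $\beta$. It differs from $P$, and it is not orthogonal to $P$ as both planes contain $\beta$. By Lemma~\ref{two} the plane $P$ is visible from $\beta$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rational}]
Let $H$ be integrable, let $P$ be a visible plane, and let $\gamma\in\A$. We claim that $\gamma\in P$ or $\gamma\perp P$. If $V$ is not $s_\gamma$-invariant then $\gamma$ lies in a visible plane, and the claim follows from Lemma~\ref{orth}. If $V$ is $s_\gamma$-invariant then $s_\gamma P$ is visible. It contains $P\cap\gamma^\perp\ne0$, so $s_\gamma P=P$ by Lemma~\ref{orth}, and the claim follows again.

Thus any $\alpha$ for which $V$ is not $s_\alpha$-invariant belongs to a component of rank at most two. For a component of higher rank, all the reflections $s_\alpha$ preserve $V$. They permute the vectors of the component up to sign and preserve the coefficients. So they generate a finite Coxeter group whose mirrors are exactly the walls of this component.

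Conversely, the Hamiltonian is the orthogonal sum of the Hamiltonians of the components and a free part. Coxeter components are integrable by \cite{H2} (see also \cite[Section~2.5]{EFMV}). A component spanning a plane $P$ has the additional integral $L_P^2+2\ip{x_P}{x_P}V_P$ of Jacobi, where $x_P$ is the projection of $x$ to $P$. Components of rank one are trivially integrable.
\end{proof}

\section{Concluding remarks}\label{concl}

Lemma~\ref{higher} shows why deformed configurations occur only in quantum theory. At a wall of integer multiplicity $k$, the quantum locus conditions require only $v_1=v_3=\dots=v_{2k-1}=0$ (see \cite{BC}). The classical monodromy detects the first non-zero odd coefficient, however high its order. So for admissible potentials classical integrability requires exact symmetry at every wall which does not split off. This agrees with the observation in \cite{FV} that the quasiclassical limit of the $AG_2$ operator with $m\to\infty$ is the ordinary $G_2$ system.

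Several classes of potentials are not covered by our classification, although Theorem~\ref{solv} applies to them. These are the trigonometric and elliptic sums over vectors which do not lie in a lattice, the rational potentials with complex or affine walls, and the potentials which combine poles with exponential terms. For the last class one may expect an answer related to the list of Oshima \cite{O}.

Finally, our integrals are meromorphic on the complex phase space. We make no claim about real analytic integrals on a real phase space, and repulsive hyperbolic systems have smooth integrals coming from scattering. It would be interesting to know whether the $AG_2$ system on a compact alcove has positive topological entropy.

\end{document}
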